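\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Kodaira dimension and variations of K3 type]{The Kodaira dimension of varieties with a variation of Hodge structure of K3 type}
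\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $k_0$ with the following property. A smooth projective variety of dimension at least $k_0$ is of general type if an open subset carries an integral variation of Hodge structure of K3 type with generically finite period map, and the local monodromies are reflections or unipotent. The constant does not depend on the rank of the variation, so the period image may have any codimension. Over a rationally connected base such a variation has fewer than $k_0$ moduli. This bounds the number of moduli of the vanishing cohomology of hyperplane sections, whenever it is of K3 type, for all smooth projective varieties at once. The main step is a uniform bound for the degree of the ramification divisor on the subvarieties of orthogonal modular varieties.
\end{abstract}
\maketitle

\section{Introduction}

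Modular varieties of large dimension tend to be of general type, even without level structure. This was found for Siegel modular varieties by Tai, Freitag, and Mumford \cite{Tai,Freitag,Mumford}. Ma \cite{Ma}, building on Gritsenko, Hulek, and Sankaran \cite{GHS07,GHS08}, proved it for every orthogonal modular variety of a rational quadratic form in dimension at least $108$. Horinaga and Maeda \cite{HM} recently treated the other classical domains of tube type.

Ma's theorem says that the \emph{general} Hodge structure of K3 type of large rank does not belong to a unirational family. It gives no information on families that fill only part of the period domain, as geometric families often do. For instance, it does not exclude a linear system with a thousand moduli inside a period domain of dimension a million. Families of K3 type are actively sought because of their relation to hyperk\"ahler manifolds \cite{Fatighenti}. Cubic fourfolds and hyperplane sections of $\mathrm{Gr}(3,10)$ have $20$ moduli, and the recent report \cite{Report} lists a variation of dimension $21$ and examples of rank $30$. We show that the number of moduli alone forces general type, whatever the rank is.

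\subsection{Kodaira dimension}

Let $B$ be a normal projective complex variety. By a \emph{variation of K3 type on $B$} we mean a polarized integral variation of Hodge structure of weight two with $h^{2,0}=1$ on a smooth dense Zariski open subset $B^\circ$. We allow Tate twists. Its \emph{number of moduli} is the generic rank of the period map. We call the variation \emph{of Lefschetz type} if the monodromy around each prime divisor of $B$ is, up to sign, a reflection or unipotent. Nodal degenerations of even-dimensional varieties and semistable degenerations have such monodromy.

\begin{thm}[Section~\ref{subsec:proof}]\label{thm:main}
There is an absolute constant $k_0$ such that the following hold for every variation of K3 type and of Lefschetz type on $B$ with $k\geq k_0$ moduli.
\begin{enumerate}
\item If $k=\dim B$ and $B$ has canonical singularities, then $B$ is of general type.
\item If $B$ is smooth, then $\Omega_B^k$ contains a pseudoeffective line bundle. In particular, $B$ is not rationally connected.
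\end{enumerate}
\end{thm}

\begin{cor}\label{cor:sections}
Let $Z\subset\mathbb P^N$ be a smooth projective variety of odd dimension. If the vanishing cohomology of its smooth hyperplane sections is of K3 type, then it has fewer than $k_0$ moduli.
\end{cor}

The bound depends neither on $\dim Z$ nor on the embedding. Part~(1) applies to the toroidal compactifications of \cite{GHS07,Ma}, and so it contains Ma's theorem with $k_0$ in place of $108$. The constant $k_0$ is effective but large, and we have not computed it. We do not bound the rank of the variation. The condition on the monodromy is relaxed in Remark~\ref{rem:order}, but we do not know whether it can be removed.

Zuo \cite{Zuo} proved that a variety with a generically finite period map is of log general type. Brunebarbe \cite{Bru16,Bru20} and Cadorel \cite{Cadorel} obtained general type after adding a sufficiently high level structure. A level structure removes the reflections, which are the main obstruction here. Singular quotients and their subvarieties are studied in \cite{CRT,CDG}.

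\subsection{Construction of cusp forms}

Let $\Lambda$ be a lattice of signature $(n,2)$, with domain $\DD$ and group $\Gamma=\mathrm O^+(\Lambda)$. Choose a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index and put $X=\Gamma'\backslash\DD$. Let $R\subset X$ be the reduced image of the divisors fixed by the reflections in $\Gamma$. Degrees are taken with respect to the Hodge line bundle $\LL$ on the Baily--Borel compactification.

\begin{thm}[Section~\ref{sec:forms}]\label{thm:degree}
There are absolute constants $C_0$ and $k_1$ such that the following hold for every closed irreducible subvariety $Y\subset X$ of dimension $k\geq k_1$ that is not contained in $R$.
\begin{enumerate}
\item We have $\deg(R\cdot Y)\leq (C_0/k)\deg Y$.
\item For all large $m$ divisible by $k$, there is a nonzero cusp form of weight $m$ on the normalization of $Y$ whose divisor contains the pullback of $(2m/k)R_i$ for each component $R_i$ of $R$.
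\end{enumerate}
\end{thm}

Part~(2) follows from part~(1) by the count of Taylor coefficients used in \cite{GHS08,Ma}. In those papers $Y=X$, and the degrees are computed from the mass formula. There is no such formula for a subvariety. We use instead a potential with logarithmic poles along $R$, as in the volume estimates of Hwang and To \cite{HT} and of Bakker and Tsimerman \cite{BT}.

The difficulty is that the number of reflective divisors near a point is not bounded as $n$ grows, so the errors from cutting off their potentials accumulate. We let the cutoff depend on the point. At each point we project the roots to the period plane and keep those in an ellipse, which is chosen to maximize the potential minus a penalty. The ellipse can follow the collective motion of the roots. The remaining error is controlled because a root with $M$ neighbors forces about $M^2$ further roots. The penalty plays the role of a Margulis function \cite{EMM}.

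\section*{Notation and conventions}

Put $V=\Lambda\otimes\R$ and assume $n\geq3$. The form $(\ ,\ )$ has $n$ positive and two negative directions. The domain $\DD$ is a component of the set of $[z]\in\mathbb P(V_\C)$ with $(z,z)=0$ and $h(z):=-(z,\bar z)>0$. The function $h$ is a metric on the tautological bundle $\LL$, with Chern form $\omega=-dd^c\log h>0$. Here $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The degree of a subvariety $Y\subset X$ of dimension $k$ equals $\int_Y\omega^k$ \cite[Section~5]{CKS}. A cusp form of weight $m$ on the normalization of $Y$ is a section of $\LL^m$ on the normalization of the closure $\overline Y$ that vanishes on the boundary. Its norm tends to zero at the boundary, since the Hodge metric has logarithmic growth.

For $x=[z]\in\DD$ let $P_x=\langle\re z,\im z\rangle$ and let $\vp_x\colon V\to P_x$ be the orthogonal projection. We omit $x$ when it is fixed, and put $v_+=v-\vp(v)$. Changing the sign of the form on $P$ gives a Euclidean inner product $\langle\ ,\ \rangle$ with norm $|\cdot|$. Thus
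\[
(v,v)=|v_+|^2-|\vp(v)|^2,\qquad |(v,w)|\leq|v|\,|w|,\qquad |\vp(v)|^2=2|(v,z)|^2/h(z).
\]

A \emph{root} is a vector $r\in V$ with $(r,r)=1$ such that the reflection $\sigma_r(v)=v-2(v,r)r$ lies in $\Gamma$. Its \emph{mirror} $\DD_r=\{x\mid\vp_x(r)=0\}$ is the fixed locus of $\sigma_r$. The letter $C$ denotes a positive absolute constant, which may change from line to line. It never depends on $n$, $\Lambda$, or $k$.

\section{Roots near a point}

\subsection{Inner products}

A root has the form $r=\delta/\sqrt m$, where $\delta\in\Lambda$ is primitive, $m=(\delta,\delta)$, and $2\delta/m\in\Lambda^\vee$. Only finitely many $m$ occur for a given $\Lambda$. For two roots,
\[
4(r,r')^2=\frac{2(\delta,\delta')}{m}\cdot\frac{2(\delta,\delta')}{m'}\in\Z .
\]
We divide the roots into four $\Gamma$-stable classes according to the parities of the $2$-adic and $3$-adic valuations of $m$. Within one class, $4(r,r')^2$ is neither $2$ nor $3$. Fix a class $\Phi$ and put
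\[
\EE=\{r-r'\mid r,r'\in\Phi,\ (r,r')=1,\ r\neq r'\}.
\]
The elements of $\EE$ are nonzero and isotropic, so they satisfy $|e|=\sqrt2\,|\vp(e)|$. If $(r,r')=1$, then $mm'$ is a square. Hence $\Phi$ and $\EE$ lie in a finite union of lattices in $V$, and their bounded subsets are finite.

\begin{lem}\label{lem:short}
There is an absolute constant $\vep\in(0,1/100]$ such that the following hold at every $x\in\DD$. Call $r\in\Phi$ short if $|\vp(r)|\leq\vep$, and call $e\in\EE$ short if $|\vp(e)|\leq3\vep$.
\begin{enumerate}
\item Two short roots have inner product $0$, $\pm\frac12$, or $\pm1$. The form is positive semidefinite on the span of any eleven short roots.
\item A short element of $\EE$ is orthogonal to all short elements of $\Phi$ and of $\EE$.
\end{enumerate}
\end{lem}

\begin{proof}
For short roots, $4(r,r')^2\leq4(1+2\vep^2)^2<5$. This gives the first assertion. There are therefore only finitely many possible Gram matrices of eleven short roots. Each has least eigenvalue at least $-11\vep^2$, since $(v,v)\geq-|\vp(v)|^2$. For small $\vep$ this forces it to be positive semidefinite.

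For (2), write $e=r_1-r_2$, and let $v$ be a short root $r_3$ or a short element $r_3-r_4$ of $\EE$. The numbers $(r_i,r_j)$ with $i\leq2<j$ lie in $\Q\sqrt c$ for a single squarefree integer $c\geq1$. Since $4(r_i,r_j)^2\in\Z$, they lie in $\frac12\sqrt c\,\Z$, and so does $(e,v)$. But $|(e,v)|\leq|e|\,|v|<\frac12$.
\end{proof}

\subsection{The roots in an ellipse}

A quadratic form $q$ on $P_x$ is \emph{admissible} if
\[
q\geq\vep^{-2}|\cdot|^2\qquad\text{and}\qquad q(\vp(e))\geq5\quad\text{for all }e\in\EE .
\]
Fix such a form. We call $r\in\Phi$ \emph{active} if $q(\vp(r))\leq1$. Active roots are short. Let $\mathcal A$ be a set of representatives of the active roots up to sign, and let $S_0$ be the number of $r\in\mathcal A$ with $q(\vp(r))\leq\frac12$.

\begin{lem}\label{lem:gram}
The eigenvalues of the matrix $\bigl((r,r')\bigr)_{r,r'\in\mathcal A}$ are at most $F:=C(1+\sqrt{S_0})$.
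\end{lem}

\begin{proof}
Distinct $r,r'\in\mathcal A$ cannot have $(r,r')=\pm1$, since then $e=r\mp r'\in\EE$ would satisfy $q(\vp(e))\leq4$. Let $M$ be the largest number of nonzero off-diagonal entries in a row. The eigenvalues are at most $1+M/2$, so it suffices to prove $S_0\geq M^2/C$ for large $M$.

Call two roots adjacent if their inner product is $\frac12$. After changing signs, some $r_0\in\mathcal A$ is adjacent to $M$ elements of $\mathcal A$. No five of these are pairwise nonadjacent. Indeed, their sum minus $\frac52r_0$ would have square at most $5-\frac{25}2+\frac{25}4<0$, contrary to Lemma~\ref{lem:short}(1). By considering a maximal pairwise nonadjacent subset, we see that any $l\geq1$ of these roots include one that is adjacent to at least $l/4-1$ of the others.

Applying this seven times gives pairwise adjacent roots $r_0,\dots,r_7$ and a set $\mathcal A'\subset\mathcal A$ of at least $4^{-7}M-2$ roots adjacent to all eight. Suppose that $a\in\mathcal A'$ is not adjacent to two other elements $b,c\in\mathcal A'$. Then $2a+b+c-\frac49(r_0+\dots+r_7)$ has square at most
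\[
7-2\cdot\tfrac49\cdot16+\tfrac{16}{81}\cdot36=-\tfrac19,
\]
which again contradicts Lemma~\ref{lem:short}(1). Hence $\mathcal A'$ has a pairwise adjacent subset with at least $|\mathcal A'|/2$ elements.

In coordinates orthonormal for $q$, the ellipse $q\leq1$ is covered by sixteen squares of side $\frac12$. So there are $l\geq|\mathcal A'|/32$ pairwise adjacent roots that project to the same square. They are linearly independent. For two of them, $a-b=\sigma_b(a)$ lies in $\Phi$ and $q(\vp(a-b))\leq\frac12$. Thus $S_0\geq\binom l2$.
\end{proof}

The next lemma splits off from the vectors $r_+$ a part that depends linearly on $\vp(r)$. Its proof is that of Douglas's factorization lemma \cite{Douglas}.

\begin{lem}\label{lem:factor}
There is a linear map $T\colon P\to P^\perp$ of operator norm at most one such that the vectors $\tilde v=v_+-T\vp(v)$ have the following properties. For short $e\in\EE$ we have $\tilde e=0$. For $r\in\mathcal A$ we have $|\tilde r|\leq2$, and
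\[
\sum_{r\in\mathcal A}\langle\tilde r,w\rangle^2\leq F|w|^2\qquad(w\in P^\perp).
\]
\end{lem}

\begin{proof}
Let $v=\sum_{r\in\mathcal A}c_rr+v'$, where $v'$ lies in the span of the short elements of $\EE$. By Lemmas~\ref{lem:short}(2) and~\ref{lem:gram},
\[
|v_+|^2=|\vp(v)|^2+(v,v)\leq|\vp(v)|^2+F\sum c_r^2 .
\]
Hence $(\vp(v),\sqrt F\,(c_r))\mapsto v_+$ is a well-defined linear map of norm at most one on a subspace of $P\oplus\R^{\mathcal A}$. Extend it by zero on the orthogonal complement, and write the extension as $(T,T')$. Then $\tilde e=0$, and the vectors $\tilde r$ are the columns of $\sqrt F\,T'$. This gives the displayed inequality. Finally, $|\tilde r|\leq|r_+|+|\vp(r)|\leq2$.
\end{proof}

\section{Construction of cusp forms}\label{sec:forms}

\subsection{The Laplacian on a complex submanifold}

We identify $T_x\DD$ with $\Hom(P,P^\perp)$ and use the invariant metric $\|\xi\|^2=\tr\xi^*\xi$. It is proportional to the K\"ahler metric of $\omega$. The isometry $g_\xi=\exp(\xi+\xi^*)$ of $V$ gives normal coordinates $\xi\mapsto g_\xi x$, and we use it to identify $P_{g_\xi x}$ with $P$. The projection at $g_\xi x$ then becomes
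\begin{equation}\label{eq:projection}
\vp_\xi(v)=\vp(g_\xi^{-1}v)=a(\xi)\vp(v)-b(\xi)\xi^*v_+,
\end{equation}
where $a(\xi)=1+\frac12\xi^*\xi+O(\|\xi\|^4)$ and $b(\xi)=1+O(\|\xi\|^2)$ are endomorphisms of $P$.

Let $W\subset\DD$ be a locally closed complex submanifold of dimension $k$ through $x$, and let $\xi_1,\dots,\xi_{2k}$ be an orthonormal basis of $T_xW$. Complex submanifolds are minimal. So the Laplacian $\Delta$ of $W$ at $x$, applied to a function on $\DD$, is the sum of its second derivatives at $\xi=0$ in the directions $\xi_i$. The complex structure is $\xi\mapsto\xi J$, where $J$ is a rotation of $P$ by a right angle. The symmetric operator $\sum_i\xi_i^*\xi_i$ commutes with $J$ and has trace $2k$. Therefore
\begin{equation}\label{eq:trace}
\sum_i\xi_i^*\xi_i=k\cdot\mathrm{id}_P .
\end{equation}
The function $\log|\cdot|^2$ is harmonic on $P\setminus\{0\}$, and the vectors $\xi^*v_+$ and $(\xi J)^*v_+$ are orthogonal and of equal length. Thus \eqref{eq:projection} and \eqref{eq:trace} give
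\begin{equation}\label{eq:log}
\Delta\log|\vp(v)|^2=2k\qquad\text{where }\vp(v)\neq0 .
\end{equation}
Since $dd^c\log|\vp(v)|^2=\omega$ there, every function $w$ on $W$ satisfies
\begin{equation}\label{eq:normalization}
dd^cw\wedge\omega^{k-1}=\frac{\Delta w}{2k}\,\omega^k .
\end{equation}

\subsection{A potential for the mirrors}

Fix a smooth nonincreasing function that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$, and let $\psi$ be its fourth power. Then $|\psi'|+|\psi''|\leq C\psi^{1/2}$. Put $\beta(s)=\max(s-2\vep^{-2},0)^8$. We regard a quadratic form $q$ on $P_x$ as a symmetric operator and write $\lambda$ for its largest eigenvalue. For $x$ outside the mirrors of $\Phi$, define
\[
U(x)=\sup_{q\ \mathrm{admissible}}\Bigl(\sum_{r\in\Phi/\pm1}\psi\bigl(q(\vp_x(r))\bigr)\log|\vp_x(r)|^2-\tr\beta(q)\Bigr).
\]
Only short roots contribute. So the sum is locally finite, uniformly in $q$, and each term is nonpositive. A large fixed multiple of $|\cdot|^2$ is admissible on a given compact subset of $\DD$. Since admissibility is a closed condition and $\beta(\lambda)\to\infty$, the supremum is attained and $U$ is upper semicontinuous. Clearly $U$ is $\Gamma$-invariant and $U\leq0$.

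\begin{lem}\label{lem:poles}
Near each $x_0\in\DD$, the function $U-\sum\log|\vp(r)|^2$ is bounded, where the sum is over the $r\in\Phi/\pm1$ with $x_0\in\DD_r$.
\end{lem}

\begin{proof}
A large fixed multiple of $|\cdot|^2$ gives the lower bound. For any admissible $q$ and any root,
\[
\psi(q(\vp(r)))\log|\vp(r)|^2\leq\log|\vp(r)|^2+\log2\lambda,
\]
because either $\psi(q(\vp(r)))=1$ or $2\lambda|\vp(r)|^2\geq1$. If $K$ mirrors of $\Phi$ pass through $x_0$, the difference is thus at most $\sup_\lambda(K\log2\lambda-\beta(\lambda))<\infty$.
\end{proof}

\begin{prop}\label{prop:laplacian}
If $k$ exceeds an absolute constant, then $\Delta U\geq-C$ in the sense of distributions on every locally closed complex submanifold $W\subset\DD$ of dimension $k$ that avoids the mirrors.
\end{prop}

\begin{proof}
Fix $x\in W$. We construct a $C^2$ function $U_0\leq U$ near $x$ with $U_0(x)=U(x)$ and $\Delta U_0(x)\geq-C$. Then $\Delta U\geq-C$ in the barrier sense, and hence in the sense of distributions, since $U$ is upper semicontinuous.

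Let $q$ attain the supremum at $x$. Raising an eigenvalue of $q$ to $2\vep^{-2}$ preserves admissibility and $\tr\beta(q)$, and does not decrease the sum. So we may assume $q\geq2\vep^{-2}|\cdot|^2$. Take $T$ from Lemma~\ref{lem:factor} and put $A(\xi)=a(\xi)-b(\xi)\xi^*T$. Then
\begin{equation}\label{eq:inverse}
A(\xi)^{-1}=1+\xi^*T+(\xi^*T)^2-\tfrac12\xi^*\xi+O(\|\xi\|^3).
\end{equation}
At the point $g_\xi x$ we use the form $q_\xi=q\circ A(\xi)^{-1}$. By \eqref{eq:projection},
\begin{equation}\label{eq:moving}
q_\xi(\vp_\xi(v))=q(y_v(\xi)),\qquad y_v(\xi)=\vp(v)-A(\xi)^{-1}b(\xi)\xi^*\tilde v .
\end{equation}

The form $q_\xi$ is admissible for small $\xi$. Indeed, $q_\xi\geq\vep^{-2}|\cdot|^2$ by continuity. If $e\in\EE$ is short at $x$, then $\tilde e=0$, so $q_\xi(\vp_\xi(e))$ is constant. For the other $e\in\EE$ we have $|\vp_\xi(e)|\geq3\vep\exp(-\|\xi\|)$, so $q_\xi(\vp_\xi(e))\geq5$. By local finiteness, roots that are not active at $x$ remain inactive for small $\xi$. We may therefore take
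\[
U_0=\sum_{r\in\mathcal A}\psi_r\log|\vp_\xi(r)|^2-\tr\beta(q_\xi),\qquad \psi_r=\psi\bigl(q(y_r(\xi))\bigr).
\]
From now on everything is evaluated at $\xi=0$, and $\nabla$ is the gradient along $W$.

We first estimate the penalty. The map $\xi\mapsto\xi^*T$ has norm at most one and rank at most four, so $\sum_i\|\xi_i^*T\|^2\leq4$. By \eqref{eq:trace} and \eqref{eq:inverse},
\[
\|\nabla q_\xi\|\leq C\lambda,\qquad \|\Delta q_\xi+2kq\|\leq C\lambda .
\]
The function $\tr\beta(q)$ has gradient $\beta'(q)$ and Hessian of norm at most $\beta''(\lambda)$. Hence
\begin{equation}\label{eq:penalty}
-\Delta\tr\beta(q_\xi)\geq2k\lambda\beta'(\lambda)-C\lambda^8 .
\end{equation}

Next put $w_r=(\sum_i|\xi_i^*\tilde r|^2)^{1/2}$ for $r\in\mathcal A$. The map $\xi\mapsto\xi^*\tilde r$ has norm at most two and rank at most two, so $w_r^2\leq8$. Lemma~\ref{lem:factor} gives $\sum_r|\xi_i^*\tilde r|^2\leq F$ for each $i$. Thus
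\begin{equation}\label{eq:energy}
\sum_{r\in\mathcal A}w_r^2\leq2kF .
\end{equation}
By \eqref{eq:inverse} and \eqref{eq:moving}, we have $\|\nabla y_r\|=w_r$ and $|\Delta y_r|=2|\sum_i\xi_i^*T\xi_i^*\tilde r|\leq4w_r$. Since $q(y_r)\leq1$ and $\lambda\geq1$, the chain rule gives
\[
|\nabla\psi_r|+|\Delta\psi_r|\leq C\lambda\,\psi_r^{1/2}w_r .
\]
The left side vanishes unless $q(\vp(r))\geq\frac12$. In that case $1/(2\lambda)\leq|\vp(r)|^2\leq1$, so $\log|\vp_\xi(r)|^2$ and its gradient are bounded by $C\lambda$. Together with \eqref{eq:log}, this yields
\[
\Delta\bigl(\psi_r\log|\vp_\xi(r)|^2\bigr)\geq2k\psi_r-C\lambda^2\psi_r^{1/2}w_r .
\]

Put $S=\sum_r\psi_r$, so that $S\geq S_0$. By the Cauchy--Schwarz inequality, \eqref{eq:energy}, and Lemma~\ref{lem:gram}, the sum of the error terms is at most
\[
C\lambda^2\sqrt{2kSF}\leq kS+C\lambda^4F\leq kS+C(S+\lambda^8).
\]
Finally, $\lambda^8\leq C(1+\lambda\beta'(\lambda))$. Adding \eqref{eq:penalty}, we obtain
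\[
\Delta U_0\geq(k-C)\bigl(S+\lambda\beta'(\lambda)\bigr)-C .
\]
The first term is nonnegative for $k\geq C$.
\end{proof}

\subsection{The degree of the ramification divisor}

\begin{proof}[Proof of Theorem~\ref{thm:degree}(1)]
Let $Y^*\to Y$ be a resolution, and let $R_\Phi$ be the pullback to $Y^*$ of the part of $R$ that comes from the class $\Phi$. Since there are four classes, it suffices to bound $\int_{R_\Phi}\omega^{k-1}$.

Choose a nonzero section $s$ of some $\LL^m$ on $\overline Y$ that vanishes on the boundary, on $R\cap Y$, and where $Y^*\to Y$ is not an isomorphism. Put $Y^\circ=\{s\neq0\}$ and $v=m^{-1}\log\|s\|^2$. Then $dd^cv=-\omega$ on $Y^\circ$, and the sets $\{v\geq-M\}$ are compact subsets of $Y^\circ$. By Proposition~\ref{prop:laplacian} and \eqref{eq:normalization}, we have $dd^cU\wedge\omega^{k-1}\geq-\delta\omega^k$ on $Y^\circ$, with $\delta=C/k$.

We claim that on $Y^*$
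\begin{equation}\label{eq:current}
dd^cU\wedge\omega^{k-1}+\delta\omega^k\geq[R_\Phi]\wedge\omega^{k-1}.
\end{equation}
Work near a point lying over $K$ mirrors of $\Phi$, and let $w=U-\sum\log|\vp(r)|^2$ be the bounded function of Lemma~\ref{lem:poles}. It satisfies $dd^cw\wedge\omega^{k-1}\geq-(\delta+K)\omega^k$ on $Y^\circ$. For $\eta>0$, the function $\max(w+\eta v,-M)$ is constant near the complement of $Y^\circ$. So it satisfies the same inequality across the complement, with $\delta+\eta$ in place of $\delta$. Letting $M\to\infty$ and then $\eta\to0$ extends the inequality for $w$. The Poincar\'e--Lelong formula now gives \eqref{eq:current}.

The function $U_{\eta,M}=\max(U+\eta v,-M)$ is constant outside a compact subset of $Y^\circ$. Hence $dd^cU_{\eta,M}\wedge\omega^{k-1}+(\delta+\eta)\omega^k$ is a positive measure of total mass $(\delta+\eta)\deg Y$. As $M\to\infty$ and $\eta\to0$, it converges weakly on $Y^*$ to the left side of \eqref{eq:current}. The mass cannot increase in the limit, so $\int_{R_\Phi}\omega^{k-1}\leq\delta\deg Y$.
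\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}(2)]
Suppose that $\DD_r$ meets $\gamma\DD_r$ with $\gamma\in\Gamma'$. Then $\sigma_r\gamma\sigma_r\gamma^{-1}\in\Gamma'$ has a fixed point and is trivial. Thus $\gamma r=\pm r$, and $\gamma r=r$ by neatness. It follows that each $R_i$ is smooth and that its equation $(r,z)$ identifies $\mathcal O(-R_i)|_{R_i}$ with $\LL|_{R_i}$. We may assume $k\geq4$. The identification is then algebraic by the Koecher principle.

Let $Z_i$ be the pullback of $R_i$ to the normalization of $Y$. It is a Cartier divisor without embedded points. Its boundary has dimension at most one, and so has codimension at least two. The direct image of each $\LL^l|_{Z_i}$ on the closure of $Z_i$ is therefore coherent \cite[Proposition~5.11.1]{EGA}. Since a power of $\LL$ extends to an ample line bundle,
\[
h^0(Z_i,\LL^l)=\frac{\deg Z_i}{(k-1)!}\,l^{k-1}+O(l^{k-2}).
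\]
A section of $\LL^m$ that vanishes on $aZ_i$ has a leading coefficient in $H^0(Z_i,\LL^{m+a})$. So vanishing on every $(2m/k)Z_i$ imposes at most
\[
\sum_i\sum_{0\leq a<2m/k}h^0(Z_i,\LL^{m+a})
=\Bigl(\bigl(1+\tfrac2k\bigr)^k-1\Bigr)\deg(R\cdot Y)\,\frac{m^k}{k!}+O(m^{k-1})
\]
linear conditions. The space of cusp forms has dimension $(\deg Y)\,m^k/k!+O(m^{k-1})$. Since $(1+2/k)^k-1<7$, part~(1) gives a nonzero solution for large $m$ once $k>7C_0$.
\end{proof}

\section{Cusps and Kodaira dimension}

\subsection{A potential at the cusps}

Let $e\in V$ be a nonzero isotropic vector. The normalization $(z,e)=1$ realizes $\DD$ as a tube domain. The imaginary part $y$ of $z$ lies in a component $\Omega$ of the cone $Q(y):=-(y,y)>0$ in $e^\perp/\R e$, and $h(z)=2Q(y)$. For $v\in e^\perp$ define $e\wedge v\in\mathfrak{so}(V)$ by $w\mapsto(w,e)v-(w,v)e$. Then $\exp(\tau\,e\wedge v)$ is the translation by $\tau v$.

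Let $\NN$ be the set of nonzero $N=e\wedge v$, for any $e$, such that $v\in\overline\Omega$ and $\exp N\in\Gamma$. The condition on $v$ says that $\exp(isN)\DD\subset\DD$ for $s\geq0$. Since $N^3=0$, the endomorphism $2N$ preserves $\Lambda$. The following function replaces the cusp form of low weight in \cite{Ma,HM}. Its cost does not grow with $n$.

\begin{prop}\label{prop:cusp}
There is a continuous $\Gamma$-invariant function $u\leq0$ on $\DD$ with $dd^cu\geq-\omega$ such that, for each $N\in\NN$,
\[
u(\exp(isN)x)\leq-s/5+O(\log s)\qquad(s\to\infty),
\]
uniformly for $x$ in a compact subset of $\DD$.
\end{prop}

\begin{proof}
Define
\begin{equation}\label{eq:u}
u([z])=\inf\Bigl(\log\frac{h(z)}{h(z')}-\frac15\sum_js_j\Bigr).
\end{equation}
The infimum is over all expressions $z=\exp(i\sum_js_jN_j)z'$, where $[z']\in\DD$, $s_j\geq0$, and the $N_j$ are finitely many elements of $\NN$ that can be written as $e\wedge v_j$ with a common $e$. Invariance, the inequality $u\leq0$, and the growth estimate follow from the definition.

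For $N=e\wedge v\in\NN$ and $x=[z]$, put
\[
\mu_N(x)=\frac{d}{ds}\log h(\exp(isN)z)\Big|_{s=0}=\partial_v\log Q(y).
\]
Scale $e$ so that $|\vp_x(e)|=1$. Then $z=p_1+ip_2$ with $p_1,p_2$ orthonormal in $P_x$. Modulo $e$ we can write $v=v_0p_2+v_+$ with $|v_+|\leq v_0$, and then $\mu_N(x)=2v_0$. The Hilbert--Schmidt norm of $N$ at $x$ is at most $2|e|\,|v|\leq2\mu_N(x)$. Hence the set
\[
\NN(x)=\{N\in\NN\mid\mu_N(x)\leq1/5\}
\]
is finite, and $\NN(x')\subset\NN(x)$ for $x'$ near $x$.

The elements of $\NN(x)$ can be written with a common $e$. Indeed, a product of two or more of the integral endomorphisms $2N$ has trace of absolute value less than one, and thus trace zero. So they generate a nilpotent associative algebra. A nonzero vector $e_0$ in the image of a longest nonzero product is killed by every $N\in\NN(x)$. It is isotropic, since it also lies in the image of one of them. If $N=e\wedge v\in\NN(x)$, then $e_0$ is orthogonal to $e$ and $v$. The span of $e,v,e_0$ is negative semidefinite, so it has dimension two. Thus $N=e_0\wedge v'$ for some $v'\in e_0^\perp$.

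Next, for $v,v'\in\overline\Omega$ we have, in the normalization above,
\[
\partial_v\partial_{v'}\log Q=-2\bigl(v_0v_0'+\langle v_+,v'_+\rangle\bigr)\leq0 .
\]
So in \eqref{eq:u}, with $x=[z]$ fixed, the derivative with respect to $s_j$ is $\mu_{N_j}([z'])-\frac15\geq\mu_{N_j}(x)-\frac15$. Decreasing $s_j$ keeps $[z']$ in $\DD$. We may therefore take $s_j=0$ unless $N_j\in\NN(x)$.

Now fix $x$ and write $\NN(x)=\{e_0\wedge v_j\}$. If this set is empty, then $u=0$ near $x$. Otherwise, near $x$ in the tube domain of $e_0$,
\[
u-\log Q(y)=\inf_{s_j\geq0}\Bigl(-\log Q\bigl(y-\textstyle\sum_js_jv_j\bigr)-\frac15\sum_js_j\Bigr),
\]
where $y-\sum_js_jv_j$ is restricted to $\Omega$. This bounds the $s_j$. The expression is jointly convex in $y$ and $(s_j)$, so its infimum is a finite convex function of $y$. Hence $u-\log h$ is continuous and plurisubharmonic.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}\label{subsec:proof}

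Take $k_0=\max(k_1,252)$. Let $p$ be the period map from the universal cover of $B^\circ$ to $\DD$, where we choose the sign of the polarization so that the lattice has signature $(n,2)$. Consider the smallest rational subspace whose complexification contains all the period lines. It has signature $(n',2)$ and is stable under the monodromy. A reflection that preserves it restricts to a reflection or to the identity. Replacing $V$ by this subspace, we may assume that the image of $p$ lies in no mirror.

By Borel's theorem \cite{Borel}, $p$ induces a morphism from a finite \'etale cover of $B^\circ$ to $X$. The closure $Y$ of its image has dimension $k$ and is not contained in $R$. Let $f$ be a cusp form of weight $m$ given by Theorem~\ref{thm:degree}(2), and let $G$ be the stabilizer of $Y$ in $\Gamma/\Gamma'$. On the normalization of $Y$ put
\[
\Psi=\prod_{g\in G}\|g^*f\|^{k/(m|G|)} .
\]
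This function is bounded and $G$-invariant. It satisfies
\begin{equation}\label{eq:Psi}
dd^c\log\Psi\geq-\tfrac k2\,\omega,\qquad \Psi=O(|\vp(r)|^2)\quad\text{near each point over a mirror }\DD_r .
\end{equation}
The pullbacks of $\Psi$, $u$, and $\omega$ descend to $B^\circ$, and we keep the same letters for them.

The pullbacks of the $k$-forms on $Y$ generate a subsheaf of rank one of $\Omega^k_{B^\circ}$. Its saturated extension to the smooth locus of $B$ is a line bundle $\mathcal M$. For a local generator $\alpha$ of $\mathcal M$, write $\omega^k=\rho\,i^{k^2}\alpha\wedge\bar\alpha$ and put
\[
\Theta=\log\rho+\log\Psi+\tfrac k4\,u .
\]
The formula $\|\alpha\|^2=e^{-\Theta}$ defines a singular metric on $\mathcal M$.

We first estimate its curvature. The holomorphic tangent bundle of $\DD$ is $\LL^{-1}\otimes\mathcal V^{1,1}$, where $\mathcal V^{1,1}=\LL^\perp/\LL$. By Griffiths's formula \cite[Section~7]{Schmid}, the curvature of $\mathcal V^{1,1}$ in a given direction is the difference of two semipositive endomorphisms, each of trace $\omega$. Curvature decreases in subbundles. So the tangent bundle of a complex submanifold of dimension $k$ has first Chern form at most $-k\omega+\omega$. Thus $dd^c\log\rho\geq(k-1)\omega$ on a dense Zariski open subset of $B^\circ$. By \eqref{eq:Psi} and Proposition~\ref{prop:cusp}, on this subset
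\begin{equation}\label{eq:Theta}
dd^c\Theta\geq(k/4-1)\,\omega .
\end{equation}

We claim that $\Theta$ is bounded above near a general point of each prime divisor of $B$. Let $t=0$ be a local equation of the divisor and let $\gamma$ be the monodromy. The $k$-form $\alpha$ does not vanish at such a point, since $\mathcal M$ is saturated. When $\gamma$ has finite order, the period map extends holomorphically to $\DD$ after taking a root of $t$ \cite[Section~4]{Schmid}. In particular, $\rho$ is bounded if $\gamma=\pm1$.

Suppose that $\pm\gamma$ is a reflection. Since it preserves $\DD$, it equals $\sigma_r$ for a root $r$. The period map is holomorphic in $\sqrt t$, so $\rho=O(|t|^{-1})$. It sends the divisor into $\DD_r$, so $\Psi=O(|t|)$ by \eqref{eq:Psi}. Hence $\rho\Psi$ is bounded.

Suppose that $\pm\gamma=\exp N$ with $N\neq0$ nilpotent. We use the nilpotent orbit theorem and the limit mixed Hodge structure \cite[Sections~4 and~6]{Schmid}. Since $h^{2,0}=1$, the endomorphism $N$ has rank two, so $N=e\wedge v$ with $e$ isotropic and $v\in e^\perp$. The nilpotent orbit lies in $\DD$ for large imaginary parameter, so $N\in\NN$. After rescaling $t$ and shrinking the neighborhood, the period map has the form $\exp(\tau N)x$, where $t=e^{2\pi i\tau}$ and $x$ stays in a compact subset of $\DD$. We may take $|\re\tau|\leq1$. Proposition~\ref{prop:cusp} gives
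\[
\tfrac k4\,u\leq\frac{k}{40\pi}\log|t|+O\bigl(\log\bigl|\log|t|\bigr|\bigr).
\]
The Schwarz lemma bounds $\omega$ by a multiple of the Poincar\'e metric, so $\rho=O(|t|^{-2})$. Since $k>80\pi$, the claim follows in this case too.

By \eqref{eq:Theta} and the claim, $\Theta$ extends as a plurisubharmonic function across the general points of all divisors, and then across codimension two. If $B$ is smooth, this shows that $\mathcal M$ is pseudoeffective. If $B$ were also rationally connected, there would be a very free rational curve through a general point. The pullback of $\Omega_B^k$ to this curve is a sum of line bundles of negative degree, so $\mathcal M$ would have negative degree. This is impossible, since $\Theta$ is finite at a general point. This proves (2).

In case (1) we have $\mathcal M=K_B$ on the smooth locus. A multiple of $K_B$ is Cartier, and its plurisubharmonic weights extend across the singular locus because $B$ is normal. Let $\pi\colon B'\to B$ be a resolution. Then $\pi^*K_B$ has a singular metric with positive curvature current. By \eqref{eq:Theta}, this current dominates a K\"ahler form on a nonempty open set. Boucksom's theorem \cite[Theorem~1.2]{Boucksom} bounds the volume from below by the integral of the top power of the absolutely continuous part. So $\pi^*K_B$ is big. Since $K_{B'}-\pi^*K_B$ is effective, $B$ is of general type. \qed

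\begin{proof}[Proof of Corollary~\ref{cor:sections}]
The vanishing cohomology is a polarized integral variation on the complement of the dual variety of $Z$ in the dual projective space. If the dual variety is a hypersurface, the monodromy around it is a reflection by the Picard--Lefschetz formula \cite[Expos\'es~XVII and~XVIII]{SGA}. Thus the variation is of Lefschetz type, and Theorem~\ref{thm:main}(2) applies.
\end{proof}

\begin{rem}\label{rem:order}
Fix $b\geq1$. Suppose that for each divisorial monodromy $\gamma$ some power $\gamma^{b'}$ with $1\leq b'\leq b$ is unipotent up to sign. If $\gamma$ acts on $\DD$ as a nontrivial element of finite order, suppose also that its fixed locus lies in a mirror. Then Theorem~\ref{thm:main} holds with a constant depending only on $b$. Indeed, for $k>e^{2b}C_0$ the proof of Theorem~\ref{thm:degree}(2) gives vanishing of order $2bm/k$, so that $\Psi=O(|\vp(r)|^{2b})$. In the coordinate $t^{1/b'}$ we obtain $\Psi=O(|t|^2)$ in the case of finite order, and $e^{ku/4}=O(|t|^2)$ in the case of infinite order if $k>80\pi b$. Both suffice, since always $\rho=O(|t|^{-2})$.
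\end{rem}

\end{document}
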